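\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumitem}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\slr}{\mathrm{SL}(2,\R)}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Recurrence problem on periodic flat surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the linear flow on $\Z^d$-periodic flat surfaces without drift. For generic such surfaces, we show that the flow is recurrent in almost every direction when a certain sum of $d$ Lyapunov exponents is less than $1$, and transient when it is greater than $1$. In particular, there are $\Z^2$-periodic flat surfaces without drift on which almost every trajectory escapes to infinity.
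\end{abstract}
\maketitle

\section{Introduction}

A $\Z^d$-periodic flat surface is a $\Z^d$-cover of a compact translation surface $X=(S,\omega)$. It is described by independent classes $\bc=(c_1,\dots,c_d)$ in $H_1(S,\Z)$: going along a closed curve $\gamma$ moves a point of the cover by $(\langle c_i,\gamma\rangle)_{i}\in\Z^d$. We write $X_\bc$ for this cover. The best known example is the unfolding of the periodic wind-tree billiard.

We say that $X_\bc$ has \emph{no drift} if $\int_{c_i}\omega=0$ for all $i$. Otherwise, by the theorem of S.~Kerckhoff, H.~Masur and J.~Smillie~\cite{KMS}, trajectories in almost every direction escape at linear speed. The linear flow in a given direction is \emph{recurrent} if almost every trajectory comes back arbitrarily close to its starting point. It is \emph{transient} if almost every trajectory eventually leaves every compact set.

This work is about the analogue of P\'olya's problem for random walks: which periodic surfaces without drift are recurrent in almost every direction?

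For $d=1$ all of them are, as W.~P.~Hooper and B.~Weiss~\cite{HW} observed; this rests on the theorem of G.~Atkinson~\cite{At}. For $d=2$, J.-P.~Conze~\cite{Co} and K.~Schmidt~\cite{Sc} proved that a centered cocycle satisfying the central limit theorem is recurrent, which settles the periodic Lorentz gas with finite horizon. Linear flows are not diffusive in general. V.~Delecroix, P.~Hubert and S.~Leli\`evre~\cite{DHL} showed that their diffusion rate is a Lyapunov exponent of the Kontsevich--Zorich cocycle, equal to $2/3$ for the wind-tree model.

Two sufficient conditions for recurrence are available. The one of N.~Chevallier and J.-P.~Conze~\cite{CC} applies when the diffusion rate is below $1/d$. The one of A.~Avila and P.~Hubert~\cite{AH} asks for a \emph{good cylinder}, that is, a cylinder whose core curve is annihilated by a flat subbundle containing $\bc$. With it, they proved that the wind-tree model is recurrent in spite of its fast diffusion. A.~Pardo~\cite{P} and K.~Fr\k{a}czek and P.~Hubert~\cite{FH} extended this to other models.

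In the opposite direction, V.~Delecroix~\cite{D} found divergent directions in the wind-tree model, but they form a null set. K.~Fr\k{a}czek and C.~Ulcigrai~\cite{FU} proved non-ergodicity for large classes of periodic surfaces, many of which are recurrent. These works leave open whether the absence of drift is enough for recurrence in almost every direction when $d\geq2$. We show that it is not, already for $d=2$.

Fix a connected component $\cH$ of a stratum in genus $g$. Let $\cZ(\bc)$ be the locus of marked surfaces $X$ in $\cH$ such that $X_\bc$ has no drift. It is a linear subspace in period coordinates, and ``almost every'' refers to Lebesgue measure on it. We call $\bc$ \emph{isotropic} if $\langle c_i,c_j\rangle=0$ for all $i,j$.

\begin{theo}\label{theo:main}
Let $d\geq2$, $g\geq\max(4,d+1)$ and $\cH=\cH^{hyp}(g-1,g-1)$. There are isotropic $d$-tuples $\bc$ with $\cZ(\bc)\neq\emptyset$. For each of them and almost every $X\in\cZ(\bc)$, the linear flow on $X_\bc$ is transient in almost every direction.
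\end{theo}

This follows from a general criterion. Let $1=\lambda_1>\dots>\lambda_g>0$ be the positive Lyapunov exponents of $\cH$. For $1\leq d\leq g-1$, put
\[\Lambda=\lambda_2+\dots+\lambda_{d+1}.\]
We say that $X$ has \emph{dense orbit} if, after rescaling to area one, its $\slr$-orbit is dense in the area one locus of $\cH$.

\begin{theo}\label{theo:criterion}
Let $\cH$ be any component of a stratum and $1\leq d\leq g-1$.
\begin{enumerate}[leftmargin=*]
\item If $\Lambda>1$, then for almost every $X\in\cZ(\bc)$ with dense orbit, the linear flow on $X_\bc$ is transient in almost every direction.
\item If $\Lambda<1$, then for every $X\in\cZ(\bc)$ with dense orbit, the linear flow on $X_\bc$ is recurrent in almost every direction.
\end{enumerate}
If $\bc$ is isotropic, almost every $X\in\cZ(\bc)$ has dense orbit.
\end{theo}

For a random walk, each of the $d$ exponents would be $1/2$ and one would recover P\'olya's threshold. Part~(2) is an anisotropic form of the criterion of~\cite{CC}. The main point is part~(1), which shows that it is sharp. Here is a concrete instance.

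\begin{coro}\label{coro:nine}
Let $f$ be the exchange of nine intervals $I_1,\dots,I_9$, of lengths $\ell_1,\dots,\ell_9$, which reverses their order, and let
\[\varphi=(\ind_{I_1}-\ind_{I_3},\ \ind_{I_7}-\ind_{I_9}).\]
For almost every choice of lengths with $\ell_1=\ell_3$ and $\ell_7=\ell_9$, so that $\varphi$ has zero mean, and for almost every $x$, the sums $\sum_{j<N}\varphi(f^jx)$ tend to infinity in $\Z^2$.
\end{coro}

We do not decide the case $\Lambda=1$. Our transient surfaces are generic in $\cZ(\bc)$, and we do not claim that any of them is the unfolding of a planar billiard.

\subsection{Strategy of the proof}
We start from the idea used by A.~Pardo~\cite[\S~4]{P} to count closed trajectories in the wind-tree model. The classes defining the cover are integral, and they grow exponentially under renormalization. It is therefore hard for a curve of bounded renormalized length to be orthogonal to them, unless it is orthogonal to their whole subbundle. He deduces that \emph{bad cylinders}, those which close up in the cover for this accidental reason, have subquadratic growth.

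We apply this idea to all pieces of trajectories which come back to their starting cell. Since the flow has to be controlled at all times, a density zero statement is not enough. We need a summable bound, with the exact exponent.

Code the flow by an exchange of $n$ intervals. The lengths of the intervals lie in a rational subspace $U$ of codimension $d$; families of this kind were studied by I.~Dynnikov and A.~Skripchenko~\cite{DS}. A piece of orbit returns to its cell exactly when its vector of visits lies in the \emph{same} subspace $U$. As with Thurston's coordinates for curves, the piece is determined by this integer vector and two more integers. Hence there are $O(T^{n-d+2})$ types of returning pieces of length about $T$.

Each type confines the lengths and the starting point to a box with sides about $1/T$. In the coordinates of this box, the equations of $U$ are the renormalized classes $c_i$, whose exterior product has size $T^\Lambda$. So $U$ cuts the box in a set of measure about $T^{-(n-d+1)-\Lambda}$. The expected number of returns is then at most about $T^{1-\Lambda}$, and the Borel--Cantelli lemma applies when $\Lambda>1$.

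The locus $\cZ(\bc)$ is a null set in the stratum. What we need to know about its points comes from the theorem of J.~Chaika and A.~Eskin~\cite{CE}. No rate of equidistribution is used.

\subsection{Side results}
The same estimate gives more precise information. Let $(\phi^\theta_t)$ be the linear flow on $X_\bc$ in direction $\theta$. In the next two statements, $1\leq d\leq g-1$, and the conclusions hold for almost every $X\in\cZ(\bc)$ with dense orbit, almost every $\theta$ and almost every $p\in X_\bc$.

\subsection*{Polynomial escape}
The diffusion rate of~\cite{DHL} is an upper limit. In the transient case we also bound the lower limit.

\begin{theo}\label{theo:escape}
If $\Lambda>1$, then
\[\liminf_{t\to\infty}\frac{\log\dist(p,\phi^\theta_tp)}{\log t}\geq\frac{\Lambda-1}{d}.\]
\end{theo}

\subsection*{Local time and range}
Let $L_T$ be the time spent by the trajectory of $p$, up to time $T$, within distance $\varrho$ of $p$. Let $V_T$ be the area of the $1$-neighborhood of this piece of trajectory.

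\begin{theo}\label{theo:range}
For every sufficiently large $\varrho$,
\[\lim_{T\to\infty}\frac{\log L_T}{\log T}=\max(1-\Lambda,0)\quad\text{and}\quad\lim_{T\to\infty}\frac{\log V_T}{\log T}=\min(\Lambda,1).\]
\end{theo}

For instance, on a generic $\Z$-cover without drift the local time is $T^{1-\lambda_2+o(1)}$.

\subsection{Structure of the paper}
In \S~\ref{sect:background} we fix notation and state the results that we quote. In \S~\ref{sect:generic} we determine the orbit closure and the growth of $\bc$ for a generic surface without drift. In \S~\ref{sect:rare} we prove the main estimate and part~(1) of Theorem~\ref{theo:criterion}. Part~(2) is proved in \S~\ref{sect:frequent}. In \S~\ref{sect:application} we deduce Theorem~\ref{theo:main} and Corollary~\ref{coro:nine}. The side results are proved in \S~\ref{sect:side}.

\section{Background}\label{sect:background}

\subsection{Flat surfaces}
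We refer to~\cite{Y} for the basic notions. Let $\Sigma$ be the set of zeros of $\omega$ and $n=2g+\#\Sigma-1$. Let $\cH_1$ be the area one locus of $\cH$ and $\nu$ its Masur--Veech probability measure. We write $g_t=\operatorname{diag}(e^t,e^{-t})$, and $r_\theta$ for the rotations. Whenever $\slr$ acts on a surface, the surface is first rescaled to area one.

\subsection*{Hodge norm and Lyapunov exponents}
We identify the homology groups of the surfaces in an $\slr$-orbit. The Hodge norm $\|\cdot\|_X$ on $H_1(S,\R)$ is dual to the $L^2$ norm on harmonic forms, and it induces norms on exterior powers. Its logarithmic derivative along $g_t$ is continuous and bounded~\cite{Fo}. The Lyapunov exponents of $\nu$ are $\pm\lambda_i$. They are non-zero and simple, by the theorems of Forni~\cite{Fo} and Avila--Viana~\cite{AV}.

The spaces
\[H_0(X)=\Big\{c\in H_1(S,\R):\int_c\omega=0\Big\}\]
form a continuous, equivariant, symplectic subbundle of rank $2g-2$. It is invariant under the Hodge star, and its exponents are $\pm\lambda_2,\dots,\pm\lambda_g$. Note that $X\in\cZ(\bc)$ means $c_i\in H_0(X)$ for all $i$.

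\begin{theo}[Chaika--Eskin~\cite{CE}]\label{theo:CE}
Let $X$ have dense orbit. For almost every $\theta$, the surface $Y=r_\theta X$ has the following properties.
\begin{enumerate}[leftmargin=*,label=(\alph*)]
\item The ray $(g_tY)_{t\geq0}$ equidistributes with respect to $\nu$.
\item The conclusion of the Oseledets theorem holds along this ray, with the exponents $\pm\lambda_i$.
\end{enumerate}
\end{theo}

By (b), every non-zero vector $v$ in an exterior power of $H_0(Y)$ has an exponent $\lim\frac1t\log\|v\|_{g_tY}$. It is at most $\Lambda$ in the $d$-th power. Also, for $1\leq i\leq g-1$, the vectors of exponent at most $\lambda_{i+1}$ form, together with $0$, a subspace of codimension $i-1$ in $H_0(Y)$.

\subsection*{Irreducibility}
Eskin--Filip--Wright~\cite{EFW} proved that the algebraic hull of $H_0$ over $(\cH_1,\nu)$ is the full symplectic group. Hence, for $d\leq g-1$, the bundle $P^d\subset\bigwedge^dH_0$ of primitive $d$-vectors has no proper non-zero measurable $\slr$-invariant subbundle. Its top exponent is $\Lambda$. The following is the main theorem of~\cite{BEW}, applied to this irreducible bundle.

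\begin{theo}[Bonatti--Eskin--Wilkinson]\label{theo:BEW}
Let $\hat\nu$ be a probability measure on the projectivization of $P^d$ which projects to $\nu$ and is invariant under the upper triangular group. Then $\hat\nu$ is carried by the Oseledets subspace of the top exponent.
\end{theo}

\subsection*{Orbit closures}
By Eskin--Mirzakhani~\cite{EM} and Eskin--Mirzakhani--Mohammadi~\cite{EMM}, there are only countably many $\mathrm{GL}^+(2,\R)$-orbit closures in $\cH$. Each of them is locally a finite union of linear subspaces in period coordinates. By Avila--Eskin--M\"oller~\cite{AEM}, the images of these subspaces in absolute cohomology are symplectic.

\subsection{From periodic surfaces to interval exchanges}\label{sect:charts}
Let $X_*\in\cZ(\bc)$ have no vertical saddle connection. Choose a horizontal segment $I$ which starts at a zero and ends on a vertical separatrix, as in the construction of zippered rectangles~\cite{Y}. The first return map of the vertical flow to $I$ is an exchange $f_\ell$ of $n$ intervals $I_1,\dots,I_n$, with lengths $\ell=(\ell_a)$ and some permutation $\pi$. This description persists, with the same $\pi$, on a neighborhood of $X_*$ in the stratum. We take the neighborhood small enough for the following to hold.
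\begin{itemize}[leftmargin=*]
\item The area and the return times are bounded above and below.
\item Each endpoint of each $I_a$ is joined to $\Sigma$ by a vertical path of bounded length.
\end{itemize}

Let $\gamma_a$ be the loop which follows the flow from $I_a$ to its first return and is closed along $I$. There is a basis $\zeta_1,\dots,\zeta_n$ of $H_1(S,\Sigma,\Z)$ with $\langle\zeta_a,\gamma_b\rangle=\delta_{ab}$ and $\int_{\zeta_a}\omega=\ell_a+i\tau_a$. Write
\[c_i=\sum_a\Phi_{ia}\zeta_a,\qquad U=\ker\Phi\subset\R^n.\]
The integer matrix $\Phi$ has rank $d$. Near $X_*$, the locus $\cZ(\bc)$ is given by $\ell\in U$ and $\tau\in U$. A \emph{chart} is a product neighborhood of $X_*$ in $\cZ(\bc)$ of this kind. Countably many charts cover all surfaces of $\cZ(\bc)$ without vertical saddle connection.

For $x\in I$ put $x_j=f_\ell^j(x)$. Let $m_N(\ell,x)\in\Z^n$ count the visits of $x_0,\dots,x_{N-1}$ to each interval. After $N$ returns, the lifted trajectory has moved by
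\[D_N(\ell,x)=\Phi\, m_N(\ell,x)\in\Z^d.\]
The elapsed time is comparable to $N$, and the distance to the starting point in $X_\bc$ is comparable to $|D_N|$, up to an additive constant. So the vertical flow on $X_\bc$ is transient if $|D_N|\to\infty$ for almost every $x$. It is recurrent if, for almost every $x$, $D_N=0$ for infinitely many $N$; this follows from Poincar\'e recurrence for the return map to one lift of $I$.

\section{Generic periodic flat surfaces without drift}\label{sect:generic}

We begin with the last assertion of Theorem~\ref{theo:criterion}.

\begin{prop}\label{prop:dense}
If $\bc$ is isotropic, almost every $X\in\cZ(\bc)$ has dense orbit.
\end{prop}

\begin{proof}
Suppose that an orbit closure meets $\cZ(\bc)$ in a set of positive measure. Then one of its local branches, a linear subspace $W$ of relative cohomology, contains all the classes which vanish on $c_1,\dots,c_d$. In particular, $W$ contains the kernel of the projection to absolute cohomology. The image of $W$ under this projection is symplectic, so its annihilator in homology is symplectic too. But this annihilator lies in the span of $\bc$, which is isotropic. Hence it is zero, $W$ is the whole space, and the orbit closure is $\cH$. We conclude because there are countably many orbit closures.
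\end{proof}

Write $\hat c=c_1\wedge\dots\wedge c_d$. We show that $\hat c$ grows as fast as it can.

\begin{prop}\label{prop:growth}
Let $d\leq g-1$ and let $X\in\cZ(\bc)$ have dense orbit. For almost every $\theta$,
\[\lim_{t\to\infty}\frac1t\log\|\hat c\|_{g_tr_\theta X}=\Lambda.\]
\end{prop}

\begin{proof}
Let $v$ be the primitive component of $\hat c$ in the Lefschetz decomposition of $\bigwedge^dH_0(X)$. Since $d\leq g-1$, some Lagrangian subspace of $H_0(X)$ meets the span of $\bc$ trivially. It contains vectors $e_1,\dots,e_d$ with $\det\langle c_i,e_j\rangle\neq0$. Multiples of the symplectic form pair trivially with $e_1\wedge\dots\wedge e_d$, so $v\neq0$. The projection to $P^d$ is equivariant and has constant norm. Thus it is enough to show that $v$ has exponent $\Lambda$.

Consider the averages
\[\frac1{2\pi T}\int_0^T\!\!\int_0^{2\pi}(g_tr_\theta)_*\delta_{[v]}\dd\theta\dd t\]
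on the projectivization of $P^d$. Their projections converge to $\nu$, by Theorem~\ref{theo:CE}(a), and the fibers are compact. So they have a limit point $\hat\nu$, which is a probability measure over $\nu$. It is $g_t$-invariant. It is also invariant under the upper unipotent group, because bounded arcs of the circles $\theta\mapsto g_tr_\theta$ approach horocycle arcs in $\slr$ as $t\to\infty$.

By Theorem~\ref{theo:BEW}, the logarithmic derivative of the norm has $\hat\nu$-integral $\Lambda$. This derivative is bounded and continuous. Hence, along a sequence $T\to\infty$, the average over $\theta$ of $\frac1T\log\|v\|_{g_Tr_\theta X}$ tends to $\Lambda$. By Theorem~\ref{theo:CE}(b), these bounded functions of $\theta$ converge almost everywhere to a limit which is at most $\Lambda$. So the limit equals $\Lambda$ almost everywhere.
\end{proof}

We call $X\in\cZ(\bc)$ \emph{typical} if it has no vertical saddle connection, it has properties (a) and (b) of Theorem~\ref{theo:CE}, and $\hat c$ has exponent $\Lambda$ along $(g_tX)_{t\geq0}$. If $X$ has dense orbit, then $r_\theta X$ is typical for almost every $\theta$. Rotations preserve $\cZ(\bc)$ and its measure class. So, by Fubini's theorem, almost every $X\in\cZ(\bc)$ with dense orbit is typical. For the same reason, a statement about the vertical flow of almost every such $X$ is a statement about almost every direction on almost every such $X$.

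We shall only look at the ray when it visits the following set.

\begin{lemm}\label{lemm:O}
There are a non-empty, open, relatively compact set $\cO\subset\cH_1$ and numbers $b,R>0$ such that, on every $Y\in\cO$,
\begin{enumerate}[leftmargin=*]
\item every closed curve with non-zero holonomy has length at least $2b$;
\item every vertical segment of length $R$ meets every horizontal segment of length $b$.
\end{enumerate}
\end{lemm}

\begin{proof}
Take $Y_0$ without vertical saddle connection, and $b$ such that (1) holds near $Y_0$. If (2) fails for all neighborhoods and all $R$, there are surfaces $Y_k\to Y_0$, each with a vertical segment of length $k$ disjoint from a horizontal segment of length $b$. In the limit we get, on $Y_0$, an infinite vertical path and a horizontal path of length $b$. The vertical path passes at most once through a zero, so it contains a regular half-leaf. This half-leaf is dense, and it crosses the horizontal path at a regular interior point. The crossing persists on $Y_k$ for large $k$, a contradiction.
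\end{proof}

By compactness, for every $Y\in\cO$, every path $\sigma$ and every harmonic form $\alpha$ on $Y$,
\begin{equation}\label{equa:harmonic}
\Big|\int_\sigma\alpha\Big|\leq C\,\big(1+\operatorname{length}_Y(\sigma)\big)\,\|\alpha\|_{L^2}.
\end{equation}
If $X$ is typical, then by equidistribution the gaps between the visits of $(g_sX)_{0\leq s\leq t}$ to $\cO$ have length $o(t)$.

\section{Returning trajectories are rare}\label{sect:rare}

Fix a chart and a value of $\tau$, and denote by $X_\ell$ the surface with parameters $(\ell,\tau)$. For $0<\epsilon<\min(1/4,\lambda_g)$ and $t_0>0$, let $G=G(\epsilon,t_0)$ be the set of $\ell$ such that $X_\ell$ is typical and, for every $t\geq t_0$,
\begin{equation}\label{equa:G}
\exists\, s\in[(1-2\epsilon)t,(1-\epsilon)t]:\qquad g_sX_\ell\in\cO\quad\text{and}\quad\|\hat c\|_{g_sX_\ell}\geq e^{(\Lambda-\epsilon)s}.
\end{equation}
For fixed $\epsilon$, these sets exhaust the typical parameters as $t_0\to\infty$.

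Let $\mu$ be the Lebesgue measure on $U\times\R$, the space of pairs $(\ell,x)$. We normalize it so that the Lebesgue measure of $\R^{n+1}$ is the product of $\mu$ and the Lebesgue measure in the transverse coordinate $\Phi\ell\in\R^d$. In this section, constants $C$ depend only on the chart and on $\cO$.

\begin{theo}\label{theo:moment}
For all sufficiently large $T$ and all $\rho\geq1$,
\[\int_{\ell\in G,\ x\in I}\#\{N\in[T,2T):|D_N(\ell,x)|\leq\rho\}\dd\mu\ \leq\ C\rho^d\,T^{1-\Lambda+4n\epsilon}.\]
\end{theo}

\begin{proof}[Proof of Theorem~\ref{theo:criterion}(1) and of Theorem~\ref{theo:escape}]
Let $0<\kappa<(\Lambda-1)/d$, and take $\epsilon$ with $d\kappa+4n\epsilon<\Lambda-1$. Apply Theorem~\ref{theo:moment} with $T=2^k$ and $\rho=(2T)^\kappa$. The bounds are summable in $k$. Hence, for almost every $\ell\in G$ and almost every $x$, we have $|D_N|>N^\kappa$ for all large $N$. Now let $t_0\to\infty$, integrate over $\tau$ and take the union over the charts. Both statements follow by \S~\ref{sect:charts} and \S~\ref{sect:generic}.
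\end{proof}

\subsection{Proof of Theorem~\ref{theo:moment}}
For $\ell\in G$ the map $f_\ell$ has no periodic point. We discard the null set of pairs $(\ell,x)$ whose orbit meets an endpoint of some $I_a$.

The \emph{type} of the piece of orbit $x_0,\dots,x_N$ is the triple $(m,r,r')$. Here $m=m_N(\ell,x)$, and $r$ and $r'$ are the ranks of $x_0$ and $x_N$ when $x_0,\dots,x_N$ are listed from left to right. Note that $N$ is the sum of the entries of $m$.

\begin{lemm}\label{lemm:type}
The type determines the order of $x_0,\dots,x_N$ in $I$ and, for each $j<N$, the interval $I_a$ which contains $x_j$.
\end{lemm}

\begin{proof}
Delete the point of rank $r'$ from the list. What remains is $x_0,\dots,x_{N-1}$ in increasing order: a block of $m_1$ points in $I_1$, then a block of $m_2$ points in $I_2$, and so on. If we delete the point of rank $r$ instead, we get the images of these points. They form the same blocks, rearranged according to $\pi$, and the order inside each block is kept. So the type determines the action of $f_\ell$ on ranks. Iterating from $r$ gives the rank of each $x_j$.
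\end{proof}

\begin{lemm}\label{lemm:count}
There are at most $C\rho^dT^{n-d+2}$ types with $N<2T$ and $|\Phi m|\leq\rho$.
\end{lemm}

\begin{proof}
Fix $d$ independent columns of $\Phi$. The vector $m$ is determined by $\Phi m\in\Z^d$ and by its $n-d$ entries outside these columns. Each of $r$ and $r'$ takes at most $2T+1$ values.
\end{proof}

The second ingredient is the following, which is proved in \S~\ref{sect:volume}.

\begin{prop}\label{prop:volume}
Let $T$ be sufficiently large and fix a type with $T\leq N<2T$. The pairs $(\ell,x)$ with $\ell\in G$ which realize this type form a set of $\mu$-measure at most
\[C\,T^{-(n-d+1)-\Lambda+4n\epsilon}.\]
\end{prop}

\begin{rema}
The factor $T^{-(n-d+1)}$ is the volume of a cube of side $1/T$ in $U\times\R$. The extra factor $T^{-\Lambda}$ comes from the growth of $\bc$. A rational subspace whose equations have large minors cuts a box in a set of small measure, when this measure is normalized by the integer lattice.
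\end{rema}

The integral in Theorem~\ref{theo:moment} is the sum of the measures of these sets, over the types with $T\leq N<2T$ and $|\Phi m|\leq\rho$. Multiplying the bounds of Lemma~\ref{lemm:count} and Proposition~\ref{prop:volume} gives the theorem. \qed

\subsection{Proof of Proposition~\ref{prop:volume}}\label{sect:volume}
The points $x_0,\dots,x_{N-1}$ and the endpoints of the $I_a$ cut $I$ into subintervals, which we call \emph{gaps}.

The translation of $f_\ell$ on each $I_a$ is an integer linear form in $\ell$, and so are the endpoints of the $I_a$. Hence, by Lemma~\ref{lemm:type}, the length of each gap is an integer linear form in $(\ell,x)\in\R^{n+1}$ which depends only on the type. Each $\ell_a$ is a sum of such forms, and so is $x$. We can therefore choose $n+1$ of them, $u_1,\dots,u_{n+1}$, which are linearly independent. Their determinant $\Delta$ is a non-zero integer. Write
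\begin{equation}\label{equa:B}
(\Phi\ell)_i=\sum_{j=1}^{n+1}B_{ij}\,u_j(\ell,x),\qquad i=1,\dots,d.
\end{equation}
For a set $J$ of $d$ indices, let $B_J$ be the corresponding square submatrix of $B$.

\emph{The gaps are small.} Let $(\ell,x)$ realize the type, with $\ell\in G$, and let $s$ be given by~\eqref{equa:G} for $t=\log T$. The vertical segment from $x_0$ to $x_{N-1}$ has length at least $C^{-1}Te^{-s}\geq C^{-1}T^\epsilon$ on $g_sX_\ell$. This exceeds $R$ when $T$ is large. The segment does not enter any gap, so Lemma~\ref{lemm:O}(2) gives
\begin{equation}\label{equa:gaps}
0\leq u_j(\ell,x)\leq Ce^{-s}\leq CT^{-1+2\epsilon}\qquad\text{for all }j.
\end{equation}

\emph{The matrix $B$ has a large minor.} We may assume that the type is realized. Fix one pair $(\ell,x)$ realizing it, with $\ell\in G$, and the corresponding $s$. Put $Y=g_sX_\ell\in\cO$.

Each endpoint of a gap is joined to $\Sigma\cup\{x_0\}$ by a vertical path of length at most $CT$ on $X_\ell$. Adding these two paths to the gap of length $u_j$, we get a path $\sigma_j$ with endpoints in $\Sigma\cup\{x_0\}$. By~\eqref{equa:gaps}, its length on $Y$ is at most $C+CTe^{-s}\leq CT^{2\epsilon}$.

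The real part of the period of $\sigma_j$ is $u_j(\ell,x)$. This remains true when $(\ell,x)$ is slightly perturbed in $\R^{n+1}$, and these parameters are linear coordinates on $H^1(S,\Sigma\cup\{x_0\},\R)$. In the same way, the real part of the period of $c_i$ is $(\Phi\ell)_i$. Therefore~\eqref{equa:B} says that
\[c_i=\sum_jB_{ij}\,\sigma_j\qquad\text{in }H_1(S,\Sigma\cup\{x_0\},\R).\]

Let $\bar\sigma_j\in H_1(S,\R)$ be the class which has the same integrals as $\sigma_j$ against all harmonic forms on $Y$. Then $c_i=\sum_jB_{ij}\bar\sigma_j$, and $\|\bar\sigma_j\|_Y\leq CT^{2\epsilon}$ by~\eqref{equa:harmonic}. Expanding the exterior product, we obtain
\[e^{(\Lambda-\epsilon)s}\leq\|\hat c\|_Y\leq C\,T^{2d\epsilon}\max_J|\det B_J|.\]
Since $e^s\geq T^{1-2\epsilon}$, there is a set $J$ with
\begin{equation}\label{equa:minor}
|\det B_J|\geq C^{-1}\,T^{\Lambda-(1+2\Lambda+2d)\epsilon}.
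\end{equation}
The matrix $B$ depends only on the type, so this inequality no longer involves the pair that we fixed.

\emph{Conclusion.} The linear map $(\ell,x)\mapsto\big(\Phi\ell,(u_j)_{j\notin J}\big)$ of $\R^{n+1}$ has determinant $\pm\Delta\det B_J$. So the $n-d+1$ forms $u_j$, $j\notin J$, are coordinates on $U\times\R$, and in these coordinates $\mu$ has density $|\Delta\det B_J|^{-1}$. By~\eqref{equa:gaps} and~\eqref{equa:minor}, and since $|\Delta|\geq1$, the measure to be estimated is at most
\[C\,T^{(-1+2\epsilon)(n-d+1)}\;T^{-\Lambda+(1+2\Lambda+2d)\epsilon}=C\,T^{-(n-d+1)-\Lambda+(2n+3+2\Lambda)\epsilon}.\]
Finally, $2\Lambda\leq2g-2\leq n-2$, so $2n+3+2\Lambda\leq4n$. \qed

\section{Returning trajectories are frequent below the threshold}\label{sect:frequent}

In this section $X\in\cZ(\bc)$ is a fixed typical surface in some chart, and constants may depend on $X$ and $\epsilon$. Put
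\[r_N(x)=\#\{1\leq j\leq N:D_j(x)=0\}.\]

\begin{theo}\label{theo:lower}
If $\Lambda<1$, then $r_N(x)\geq N^{1-\Lambda-o(1)}$ for almost every $x\in I$.
\end{theo}

This implies Theorem~\ref{theo:criterion}(2), because $r_\theta X$ is typical for almost every $\theta$ whenever $X$ has dense orbit. The proof is a pigeonhole argument, as in~\cite{CC,Sc}, applied to an anisotropic box. The box is provided by the deviation bound of A.~Zorich~\cite{Z} (see also~\cite{DHL}). We recall its proof, since we need it uniformly in the starting point.

\begin{lemm}\label{lemm:box}
For every $\epsilon>0$ and every $N$, the vectors $D_j(x)$, for $j\leq N$ and $x\in I$ with infinite orbit, take at most $CN^{\Lambda+2d\epsilon}$ values.
\end{lemm}

\begin{proof}
By Theorem~\ref{theo:CE}(b), the real span of $\bc$ has a basis $\psi_1,\dots,\psi_d$ in which $\psi_i$ has exponent at most $\lambda_{i+1}$. Choose times $t_k$ with $g_{t_k}X\in\cO$ and $t_k+1\leq t_{k+1}\leq(1+\epsilon)t_k$, the first of them being large. Let $I^k\subset I$ be the initial subsegment which has length $b$ on $g_{t_k}X$.

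A \emph{loop of level $k$} is a piece of trajectory between consecutive visits to $I^k$, closed along $I^k$. By Lemma~\ref{lemm:O}, its vertical part has length between $b$ and $R$ on $g_{t_k}X$. By~\eqref{equa:harmonic}, its intersection number with $\psi_i$ is then at most $C\|\psi_i\|_{g_{t_k}X}\leq Ce^{(\lambda_{i+1}+\epsilon)t_k}$ in absolute value.

Take a piece of orbit with at most $N$ steps, and remove from it as many loops as possible, starting with the highest level. Only levels with $e^{t_k}\leq CN$ occur. The loops of level $k$ are taken from at most two subpieces, each of which visits $I^{k+1}$ at most once. So there are at most $Ce^{t_{k+1}-t_k}\leq Ce^{\epsilon t_k}$ of them. A bounded number of steps is left over.

Summing over $k$, the intersection number of the piece with $\psi_i$ is at most $CN^{\lambda_{i+1}+2\epsilon}$ in absolute value. These intersection numbers are $d$ fixed independent linear forms in $D_j(x)$. So $D_j(x)$ lies in a parallelepiped which contains at most $CN^{\Lambda+2d\epsilon}$ integer points.
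\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:lower}]
Take $\epsilon$ small, and let $M=\lceil N^{1-\Lambda-(2d+1)\epsilon}\rceil$ and $A=\{x:r_N(x)<M\}$. Along any orbit, at most $M$ of the times $j<N$ with $x_j\in A$ have the same value of $D_j$. Otherwise, the point visited at the first of these times would return $M$ times within $N$ steps. By Lemma~\ref{lemm:box}, the orbit visits $A$ at most $CMN^{\Lambda+2d\epsilon}$ times before time $N$. Integrating over the starting point, we see that $A$ has measure at most $CN^{-\epsilon}$. We conclude by the Borel--Cantelli lemma along $N=2^k$, since $r_N$ increases with $N$.
\end{proof}

\section{Application to hyperelliptic surfaces}\label{sect:application}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Eskin--Kontsevich--Zorich~\cite{EKZ} proved that
\[\lambda_1+\dots+\lambda_g=\frac{g+1}{2}\qquad\text{on }\cH^{hyp}(g-1,g-1).\]
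So the numbers $\lambda_2,\dots,\lambda_g$ have mean $1/2$. They are distinct and, when $g\geq4$, there are at least three of them. The mean of the two largest is thus greater than $1/2$, and $\Lambda\geq\lambda_2+\lambda_3>1$.

If $X$ is a square-tiled surface in $\cH$, then $H_0(X)$ is a rational symplectic space of dimension $2g-2\geq2d$. It contains an isotropic $d$-tuple $\bc$ of independent integer classes, and $X\in\cZ(\bc)$. Theorem~\ref{theo:criterion} now gives the result.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:nine}]
The suspensions of the order reversing permutation on nine letters lie in $\cH^{hyp}(3,3)$, see~\cite{KZ}. In relative homology we have $\gamma_a-\gamma_{a+1}=\pm(\zeta_a+\zeta_{a+1})$, with a sign which does not depend on $a$. Hence
\[c_1=\zeta_1-\zeta_3=\pm(\gamma_1-2\gamma_2+\gamma_3),\qquad c_2=\zeta_7-\zeta_9=\pm(\gamma_7-2\gamma_8+\gamma_9)\]
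are absolute classes, and $\langle c_1,c_2\rangle=0$ because $\langle\zeta_a,\gamma_b\rangle=\delta_{ab}$. For this pair, $U=\{\ell_1=\ell_3,\ \ell_7=\ell_9\}$ and $D_N$ is the Birkhoff sum of $\varphi$.

The vector $\tau=(1,1,1,1,0,-1,-1,-1,-1)$ lies in $U$, and it is a suspension datum for every positive $\ell$. The same is true of all nearby vectors in $U$. By Theorem~\ref{theo:main}, the vertical flow of the cover is transient for almost every such pair $(\ell,\tau)$. This property depends only on $\ell$.
\end{proof}

\begin{rema}
Genus four is the first in which $\Lambda>1$ occurs. In genus three, the sum $\lambda_1+\lambda_2+\lambda_3$ is less than $2$ on every component except $\cH^{hyp}(2,2)$, where it equals $2$ (see~\cite{EKZ}). So, outside this component, a $\Z^2$-cover without drift of a genus three surface with dense orbit is recurrent in almost every direction.
\end{rema}

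\begin{rema}
The recurrence criterion in~\cite[\S~8.3]{P} is stated for continuous equivariant subbundles and applied to flat ones. The argument needs a good cylinder to remain good on nearby surfaces, which is automatic in the flat case. This condition cannot be dropped. The bundle $H_0$ is continuous and equivariant, and it annihilates the core curve of any one-cylinder surface, but the covers of Theorem~\ref{theo:main} are transient.
\end{rema}

\section{Side results}\label{sect:side}

Theorem~\ref{theo:escape} was proved in \S~\ref{sect:rare}. Here we prove Theorem~\ref{theo:range}. Put $\chi=\max(1-\Lambda,0)$.

\subsection{Local time}
Fix $\rho\geq1$. By Theorem~\ref{theo:moment} and Markov's inequality, the pairs $(\ell,x)$ with $\ell\in G$ and
\[\#\{N\in[T,2T):|D_N|\leq\rho\}>T^{\chi+(4n+1)\epsilon}\]
have measure at most $C\rho^dT^{-\epsilon}$. This is summable along $T=2^k$. Letting $t_0\to\infty$ and then $\epsilon\to0$, we get, for almost every typical $\ell$ and almost every $x$,
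\begin{equation}\label{equa:upper}
\#\{j\leq N:|D_j|\leq\rho\}\leq N^{\chi+o(1)}.
\end{equation}
By \S~\ref{sect:charts}, this gives $L_T\leq T^{\chi+o(1)}$.

Conversely, if $\varrho$ is large, each time $j$ with $D_j=0$ contributes a definite amount to the local time. So the lower bound follows from Theorem~\ref{theo:lower} when $\Lambda<1$. It is trivial when $\Lambda\geq1$.

\subsection{Range}
The area $V_T$ is comparable to the number of distinct values among $D_0,\dots,D_{N-1}$, where $N$ is comparable to $T$. By Lemma~\ref{lemm:box}, this number is at most $N^{\min(\Lambda,1)+o(1)}$.

For the lower bound, fix a parameter $\ell$ for which~\eqref{equa:upper} holds almost everywhere, and fix $\epsilon>0$. Let $E$ be the set of $x$ such that $r_N(x)\leq N^{\chi+\epsilon}$ for all $N\geq N_0$. These sets exhaust almost all of $I$ as $N_0\to\infty$. By Birkhoff's theorem, the orbit of almost every $x\in E$ visits $E$ with positive frequency. For $N\geq N_0$, at most $N^{\chi+\epsilon}+1$ of the times $j<N$ with $x_j\in E$ have the same value of $D_j$. So the number of values is at least a positive multiple of $N^{1-\chi-\epsilon}$ for large $N$. Since $1-\chi=\min(\Lambda,1)$, this completes the proof. \qed

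\end{document}
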